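\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\e}{{\rm e}}
\newcommand{\dd}{\,{\rm d}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{rem}[proposition]{Remark}
\newenvironment{remark}{\begin{rem}\rm}{\hfill$\Box$\end{rem}}
\newenvironment{proof}{\noindent{\it Proof}. }{\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\title{Discrete Fourier type constructions and analysis of uniformly bounded orthonormal bases on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct and analyze explicit orthonormal bases, bounded by a constant independent of the degree, for (i) the real spherical harmonics of every degree on the three-dimensional sphere; and (ii) the homogeneous holomorphic polynomials of every degree on the unit sphere of $\C^{d+1}$, for every $d$. By (i), the existence of a uniformly bounded orthonormal basis of Laplace eigenfunctions does not characterize flat manifolds, which answers a question of Toth and Zelditch. Result (ii) settles in all dimensions a problem solved by Bourgain for $\C^2$ and $\C^3$. Both constructions apply discrete Fourier type transforms to the azimuthal modes, and the analysis rests on estimates for the latitudinal profiles that are uniform in the mode.
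\end{abstract}

\noindent{\bf Key words:} Spherical harmonics, uniformly bounded basis, discrete Fourier transform, sphere

\medskip
\noindent{\bf AMS subject classifications:} 33C55, 42C05, 32A35, 58J50

\medskip
\noindent{\bf Running title:} Uniformly bounded bases on spheres

\section{Introduction}\label{sec:intro}

An orthonormal system $\{\Phi_j\}$ on a probability space is uniformly bounded if
\begin{equation}\label{eq:ub}
\sup_j\|\Phi_j\|_{L^\infty}<\infty .
\end{equation}
The model example is the system of exponentials on a flat torus, which is also a basis of eigenfunctions of the Laplacian. Toth and Zelditch~\cite{TZ} asked which compact Riemannian manifolds have an orthonormal basis of eigenfunctions satisfying~\eqref{eq:ub}, and whether this property characterizes the flat ones. They proved flatness in the setting of joint eigenfunctions of quantum completely integrable systems.

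Round spheres are the natural test case, because their large eigenspaces leave much freedom in the choice of the basis. The standard spherical harmonics of degree $n$ grow like a power of $n$. Random bases do much better: VanderKam~\cite{VK} obtained a polylogarithmic bound on $\Sp^2$, and Burq and Lebeau~\cite{BL} obtained $\mathcal O(\sqrt{\log n})$ in every dimension. We know of no better bound for a complete eigenbasis on a sphere of dimension at least two.

A closely related problem concerns the space ${\cal P}_n^d$ of homogeneous holomorphic polynomials of degree $n$ on $\Sp^{2d+1}\subset\C^{d+1}$. Ryll and Wojtaszczyk~\cite{RW} found one bounded normalized element in each degree. Bourgain constructed uniformly bounded orthonormal bases for $d=1$ in~\cite{B85} and for $d=2$ in~\cite{B16}, and left the higher dimensional case open. For general $d$, and more generally for positive line bundles, Shiffman~\cite{Sh} obtained bounded orthonormal systems spanning a fixed proportion of the space. Marzo and Ortega-Cerd\`a~\cite{MO} raised the proportion to $1-\varepsilon$, with a bound depending on $\varepsilon$. To our knowledge, complete bases were not available for any $d\ge3$.

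The aim of this article is to settle both problems. Let ${\cal H}_n$ be the space of spherical harmonics of degree $n$ on $\Sp^3$. It has dimension $(n+1)^2$, whereas Bourgain's basis of ${\cal P}_n^1\subset{\cal H}_n$ has $n+1$ elements. We construct real orthonormal bases $\{Y_j\}$ of ${\cal H}_n$ and orthonormal bases $\{F_\beta\}$ of ${\cal P}_n^d$ such that, for all $n$,
\begin{equation}\label{eq:main}
\|Y_j\|_{L^\infty(\Sp^3)}\le C,\qquad \|F_\beta\|_{L^\infty(\Sp^{2d+1})}\le C_d .
\end{equation}

Our use of rings of equally spaced longitudes is motivated by the analysis of interpolation on $\Sp^2$ by Dom\'{\i}nguez and Ganesh~\cite{DG}, which builds on the matrix-free operators of Ganesh and Mhaskar~\cite{GM}. In~\cite{DG} a function is split into azimuthal Fourier modes, and the latitudinal profiles are estimated with constants independent of the mode. The modes are then recombined by a discrete Fourier transform on equally spaced longitudes, where they interact only through an aliasing sum. Our constructions have a similar outline, with the transform now used to produce a basis.

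Two difficulties arise. First, the modes of ${\cal P}_n^d$ are indexed by a simplex, which carries no obvious Fourier transform. We use the exterior power of the one dimensional transform, that is, the antisymmetric discrete Fourier transform (see~\cite{KP}). As in Bourgain's constructions, the Fourier matrix is twisted by a unimodular sequence. Ours is a quadratic phase of Hardy--Littlewood type~\cite{HL}, and its aliasing sum stays bounded up to the faces of the simplex.

Second, ${\cal H}_n$ is much larger than ${\cal P}_n^1$. We fill it with superpositions of rotated copies of bounded elements of ${\cal P}_n^1$. For this we need a second orthonormal basis of ${\cal P}_n^1$ whose elements have the smallest possible order of $L^1$ norm. We obtain it by assigning a ring of equally spaced longitudes to each band of modes, through the local cosine transform of Malvar~\cite{Ma} and Coifman and Meyer~\cite{CM}. The result is a spherical analogue of the Wilson bases of~\cite{DJJ,FGW}. The device of mixing localized functions by a matrix with small entries is used in~\cite{Sh,MO}.

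The rest of the article is arranged as follows. In Section~\ref{sec:bases} we define the two bases of holomorphic polynomials and verify their orthonormality. Section~\ref{sec:profiles} collects properties of the latitudinal profiles. (Their proofs are in Appendix~\ref{sec:app}.) In Section~\ref{sec:bounds} we prove optimal order bounds for both bases, including the second estimate in~\eqref{eq:main}. In Section~\ref{sec:eig} we construct the eigenbasis on $\Sp^3$ and prove the first.

\section{Discrete Fourier type bases on the sphere}\label{sec:bases}

Throughout, $\e(t):=\exp(2\pi{\rm i}t)$, $|t|_*$ is the distance from $t$ to $\Z$, and $C$ denotes a constant depending at most on $d$. Norms and inner products on a sphere refer to the normalized surface measure $\sigma$. We write the points of $\Sp^{2d+1}$ as
\[
z_i=\sqrt{p_i}\,\e(\phi_i),\qquad i=0,\ldots,d,\qquad p_i\ge0,\quad p_0+\cdots+p_d=1 .
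\]
Let $\Delta_n$ be the set of multi-indices $\alpha=(\alpha_0,\ldots,\alpha_d)$ with $|\alpha|=n$, and let $D:=\binom{n+d}{d}$ be its cardinality. The normalized monomials
\begin{equation}\label{eq:Z}
Z_\alpha(z):=\Big(D\,\frac{n!}{\alpha!}\Big)^{1/2}z^\alpha=\sqrt D\,Q_\alpha(p)\,\e(\alpha\cdot\phi),\qquad
Q_\alpha(p):=\Big(\frac{n!}{\alpha!}\,p^\alpha\Big)^{1/2},
\end{equation}
with $\alpha\in\Delta_n$, form an orthonormal basis of ${\cal P}_n^d$~\cite[Proposition~1.4.9]{Ru}. Thus each $Z_\alpha$ is a single azimuthal mode with latitudinal profile $Q_\alpha$.

\subsection{A basis indexed by the simplex}

Let $L:=n+d$ and
\[
k_a(\alpha):=\alpha_1+\cdots+\alpha_a+a-1,\qquad a=1,\ldots,d .
\]
This is a bijection from $\Delta_n$ onto the integer tuples $0\le k_1<\cdots<k_d\le L-1$. For $\alpha,\beta\in\Delta_n$ we define
\begin{align}
U_{\beta\alpha}&:=L^{-d/2}\det\Big[\e\big(k_a(\beta)k_b(\alpha)/L\big)\Big]_{a,b=1}^d,\label{eq:U}\\
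F_\beta&:=\sum_{\alpha\in\Delta_n}U_{\beta\alpha}\,\e\Big(\frac{\sqrt2}{2}\sum_{i=0}^d\alpha_i^2\Big)Z_\alpha .\label{eq:F}
\end{align}

\begin{proposition}\label{prop:F}
The functions $F_\beta$, $\beta\in\Delta_n$, form an orthonormal basis of ${\cal P}_n^d$.
\end{proposition}
\begin{proof}
The entries of $U$ are the $d\times d$ minors of the unitary matrix $[L^{-1/2}\e(jk/L)]_{j,k=0}^{L-1}$. By the Cauchy--Binet formula, the entries of $UU^*$ are the corresponding minors of the identity. Hence $U$ is unitary, and the remaining factor in~\eqref{eq:F} is unimodular.
\end{proof}

\subsection{A basis indexed by rings of longitudes}\label{sec:rings}

In this part $d=1$. We abbreviate $Z_m:=Z_{(n-m,m)}$, $Q_m:=Q_{(n-m,m)}$, $p:=p_1$ and $\phi:=\phi_1-\phi_0$, so that
\begin{equation}\label{eq:Zm}
Z_m(z)=\sqrt{n+1}\,Q_m(p)\,\e(n\phi_0)\,\e(m\phi),\qquad m=0,\ldots,n .
\end{equation}
Under $\sigma$, the variables $p$ and $\phi$ (modulo $1$) are independent and uniform on $[0,1]$.

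Let $s:=\lfloor\sqrt{n+1}\rfloor-1$. We divide the modes $0,\ldots,n$ into consecutive bands $b=0,\ldots,2s$ of lengths
\[
L_b=L_{2s-b}:=b+1\quad(0\le b<s),\qquad L_s:=n+1-s(s+1).
\]
Then $s+1\le L_s\le3s+3$, and hence
\begin{equation}\label{eq:Lb}
b+1\le L_b\le3(b+1),\qquad 0\le b\le s .
\end{equation}
Band $b$ lies between the half-integers $a_b$ and $a_{b+1}$, where $a_0:=-\frac12$ and $a_{b+1}:=a_b+L_b$. With $L_{-1}=L_{2s+1}:=1$, set $\eta_b:=\frac12\min(L_{b-1},L_b)$. These overlap radii satisfy
\begin{equation}\label{eq:eta}
\eta_b+\eta_{b+1}\le L_b,\qquad \min(\eta_b,\eta_{b+1})\ge L_b/12 .
\end{equation}

Let $\rho(t):=\sin\big(\frac\pi4(1+\sin\frac{\pi t}2)\big)$ for $|t|\le1$, extended by $0$ for $t<-1$ and by $1$ for $t>1$. Then $\rho'$ is Lipschitz and $\rho(t)^2+\rho(-t)^2=1$. For $r=0,\ldots,L_b-1$ we define the longitudes, windows and polynomials
\begin{gather}
\phi_{b,r}:=\frac{r+1/2}{2L_b},\qquad
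w_b(x):=\rho\Big(\frac{x-a_b}{\eta_b}\Big)\rho\Big(\frac{a_{b+1}-x}{\eta_{b+1}}\Big),\nonumber\\
v_{b,r}:=\sqrt{2/L_b}\,\sum_{m=0}^n w_b(m)\cos\big(2\pi\phi_{b,r}(m-a_b)\big)Z_m .\label{eq:v}
\end{gather}
For each $b$, the numbers $\pm\phi_{b,r}$ are $2L_b$ equally spaced longitudes modulo $1$.

We also need the map $\iota(z_0,z_1):=(\bar z_1,-\bar z_0)$, which preserves $\sigma$ and commutes with $SU(2)$, and the antiunitary operator
\[
Ju:=\overline{u\circ\iota},\qquad JZ_m=(-1)^mZ_{n-m},\qquad J^2=(-1)^n\quad\text{on }{\cal P}_n^1 .
\]

\begin{proposition}\label{prop:v}
The functions $v_{b,r}$ form an orthonormal basis of ${\cal P}_n^1$, and
\begin{equation}\label{eq:Jv}
Jv_{b,r}=\pm v_{2s-b,\,L_b-1-r}.
\end{equation}
\end{proposition}
\begin{proof}
The matrix of the type IV discrete cosine transform,
\begin{equation}\label{eq:H}
H^{(M)}_{rj}:=\sqrt{2/M}\,\cos\big(\pi(r+\tfrac12)(j+\tfrac12)/M\big),\qquad 0\le r,j<M,
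\end{equation}
is orthogonal. Hence the functions $v^0_{b,r}$, obtained from~\eqref{eq:v} by replacing $w_b$ with the indicator of band $b$, form an orthonormal basis.

For $1\le b\le2s$ and each half-integer $t\in(0,\eta_b)$, let $T$ act on the pair $Z_{a_b\pm t}$ as the rotation
\[
TZ_{a_b\pm t}:=\rho(t/\eta_b)Z_{a_b\pm t}\pm\rho(-t/\eta_b)Z_{a_b\mp t},
\]
and let $T$ fix the other modes. By~\eqref{eq:eta} the pairs are disjoint, so $T$ is unitary. The cosine in~\eqref{eq:v} is even about $a_b$ and odd about $a_{b+1}$. Therefore $Tv^0_{b,r}=v_{b,r}$, which proves the first claim.

Next, let $b':=2s-b$, $t:=m-a_{b'}$ and $\omega:=2\pi\phi_{b,r}$. By the symmetry of the bands, $w_b(n-m)=w_{b'}(m)$ and $n-m-a_b=L_b-t$. Since $t$ is a half-integer,
\[
\cos\big(\omega(L_b-t)\big)=(-1)^r\sin\omega t,\qquad
\cos\big((\pi-\omega)t\big)=(-1)^{t-1/2}\sin\omega t .
\]
Moreover $\pi-\omega=2\pi\phi_{b',L_b-1-r}$, and $(-1)^{t-1/2}(-1)^{n-m}$ does not depend on $m$. Comparing the coefficients of $Z_m$ gives~\eqref{eq:Jv}.
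\end{proof}

\section{Latitudinal profiles of the azimuthal modes}\label{sec:profiles}

For $\lambda\ge0$ and $m\in\Z$, let
\[
g_\lambda(m):=\big(\exp(-\lambda)\lambda^m/m!\big)^{1/2}\quad(m\ge0),\qquad g_\lambda(m):=0\quad(m<0),
\]
with $0^0=1$. The usual representation of multinomial probabilities by Poisson probabilities factorizes the profiles:
\begin{equation}\label{eq:factor}
Q_\alpha(p)=c_n\prod_{i=0}^d g_{np_i}(\alpha_i),\qquad c_n:=\big(\exp(n)\,n!/n^n\big)^{1/2}\le C(1+n)^{1/4}.
\end{equation}
For a sequence $A$ on $\Z$ we write $\nabla A(m):=A(m)-A(m-1)$ and $\widehat A(t):=\sum_mA(m)\e(mt)$. We shall use the product rule
\begin{equation}\label{eq:leibniz}
\nabla^2(AB)(m)=\nabla^2A(m)\,B(m)+2\,\nabla A(m-1)\,\nabla B(m)+A(m-2)\,\nabla^2B(m)
\end{equation}
and its first order analogue. The following results are proved in Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:poisson}
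Let $\lambda\ge0$, $W:=\sqrt{1+\lambda}$ and $\nu=0,1,2$. Then
\begin{align}
|\nabla^\nu g_\lambda(m)|&\le C(1+m)^{-1/4-\nu/2}\exp\big(-(\sqrt m-\sqrt\lambda)^2/4\big),&&m\ge0,\label{eq:g1}\\
|\nabla^\nu g_\lambda(m)|&\le CW^{-1/2-\nu}\exp\big(-|m-\lambda|/(8W)\big),&&m\in\Z.\label{eq:g2}
\end{align}
\end{lemma}

\begin{corollary}\label{cor:binomial}
Let $d=1$ and set $Q_m:=0$ for $m\notin[0,n]$. For $0\le m\le3n/4$, $p\in[0,1]$ and $\nu=0,1,2$, the differences with respect to $m$ satisfy
\[
|\nabla^\nu Q_m(p)|\le C(1+m)^{-1/4-\nu/2}\exp\big(-(\sqrt m-\sqrt{np})^2/4\big).
\]
\end{corollary}

\begin{lemma}\label{lem:parts}
If $W\ge1$, $\sum_m|A(m)|\le K$ and $\sum_m|\nabla^2A(m)|\le KW^{-2}$, then
\[
|\widehat A(t)|\le4K(1+W|t|_*)^{-2},\qquad t\in\R .
\]
\end{lemma}

\begin{corollary}\label{cor:fourier}
Let $\lambda\ge0$ and $W:=\sqrt{1+\lambda}$. For all $h\in\Z$ and $t\in\R$,
\begin{gather}
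\int_0^1|\widehat{g_\lambda}(\tau)|\dd\tau\le CW^{-1/2},\label{eq:L1hat}\\
\Big|\sum_m g_\lambda(m+h)g_\lambda(m)\e(mt)\Big|\le C\exp\Big(-\frac{|h|}{16W}\Big)(1+W|t|_*)^{-2}.\label{eq:corr}
\end{gather}
\end{corollary}

\section{Optimal order bounds for the holomorphic bases}\label{sec:bounds}

This section is devoted to the next two theorems.

\begin{theorem}\label{theo:flat}
For every $d\ge1$ there exists $C_d$ such that, for all $n\ge0$, the orthonormal basis~\eqref{eq:F} of ${\cal P}_n^d$ satisfies
\[
\|F_\beta\|_{L^\infty(\Sp^{2d+1})}\le C_d,\qquad\beta\in\Delta_n .
\]
In particular, the Hardy space $H^2$ of the unit ball of $\C^{d+1}$ has a uniformly bounded orthonormal basis of homogeneous polynomials.
\end{theorem}

\begin{theorem}\label{theo:local}
There exists $C$ such that, for all $n\ge0$, the orthonormal basis~\eqref{eq:v} of ${\cal P}_n^1$ satisfies
\begin{equation}\label{eq:local}
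\max_{b,r}\|v_{b,r}\|_{L^1(\Sp^3)}\le\frac C{\sqrt{n+1}},\qquad
\max_{z\in\Sp^3}\sum_{b,r}|v_{b,r}(z)|\le C\sqrt{n+1}.
\end{equation}
\end{theorem}

Both orders in~\eqref{eq:local} are optimal, since $\sum_j|v_j(z)|^2=n+1$ for every orthonormal basis $\{v_j\}$ of ${\cal P}_n^1$.

\subsection{Fourier analysis}

For $h\in\Z^d$ we write $\bar h:=h_1+\cdots+h_d$. We begin with the aliasing sum produced by the quadratic phase. The essential point is that the widths $W_i$ may be of completely different sizes, as happens near the faces of the simplex.

\begin{lemma}\label{lem:alias}
For all $W_1\ge\cdots\ge W_d\ge1$,
\begin{equation}\label{eq:alias}
\sum_{h\in\Z^d}\prod_{i=1}^d\exp\Big(-\frac{|h_i|}{16W_i}\Big)\Big(1+W_i\big|\sqrt2\,(h_i+\bar h)\big|_*\Big)^{-2}\le C .
\end{equation}
\end{lemma}
\begin{proof}
If $m\ge1$ and $l$ is the integer nearest to $m\sqrt2$, then $1\le|2m^2-l^2|\le4m|m\sqrt2|_*$. Thus
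\begin{equation}\label{eq:dioph}
|m|\,|m\sqrt2|_*\ge1/4,\qquad m\in\Z\setminus\{0\}.
\end{equation}
Let $\Gamma\subset\R^{2d}$ be the lattice of points $(x,y)$ with
\[
x_i=h_i/W_i,\qquad y_i=W_i\big(\sqrt2\,(h_i+\bar h)-l_i\big),\qquad h,l\in\Z^d .
\]
We claim that the origin is the only point of $\Gamma$ with all coordinates at most $\varepsilon:=1/(2\sqrt{d+2})$ in modulus.

Consider such a point. We show by induction on $j$ that $h_j=-\bar h$. If this holds for all smaller indices, then $j\bar h=h_j+\cdots+h_d$. Since $|h_i|\le\varepsilon W_i\le\varepsilon W_j$ for $i\ge j$, we obtain
\[
|h_j+\bar h|\le(d+1)\varepsilon W_j,\qquad\big|\sqrt2\,(h_j+\bar h)\big|_*\le\varepsilon/W_j .
\]
The product of these bounds is less than $1/4$, so~\eqref{eq:dioph} forces $h_j+\bar h=0$. Summing over $j$ gives $\bar h=0$. Hence $h=0$, and then $l=0$, which proves the claim.

The sum in~\eqref{eq:alias} is at most $\sum_\Gamma\Psi$, where $\Psi(x,y):=\prod_i\exp(-|x_i|/16)(1+|y_i|)^{-2}$. By the claim, the open cubes of side $\varepsilon$ centered at the points of $\Gamma$ are disjoint. On each of them $\Psi$ varies by a bounded factor. Therefore $\sum_\Gamma\Psi\le C\varepsilon^{-2d}\int_{\R^{2d}}\Psi\le C$.
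\end{proof}

\begin{proposition}\label{prop:theta}
For all $n$, all $p$ and all $\theta\in\R^{d+1}$,
\begin{equation}\label{eq:theta}
\Big|\sum_{\alpha\in\Delta_n}Q_\alpha(p)\,\e\Big(\frac{\sqrt2}{2}\sum_{i=0}^d\alpha_i^2+\theta\cdot\alpha\Big)\Big|\le C .
\end{equation}
\end{proposition}
\begin{proof}
The statement is invariant under permutations of the indices, so we may assume $p_0\ge\cdots\ge p_d$. Let $g_i:=g_{np_i}$ and $W_i:=\sqrt{1+np_i}$. Then $W_0^2\ge(1+n)/(d+1)$, and~\eqref{eq:factor} and~\eqref{eq:L1hat} give
\begin{equation}\label{eq:first}
c_n\int_0^1|\widehat{g_0}(t)|\dd t\le C .
\end{equation}

Write $\alpha=(n-\bar m,m)$ with $m\in\Z^d$. Because each $g_i$ vanishes at the negative integers, after inserting~\eqref{eq:factor} we may sum over all $m\in\Z^d$. We now use
\[
g_0(n-\bar m)=\int_0^1\widehat{g_0}(t)\,\e\big((\bar m-n)t\big)\dd t,\qquad
\sum_{i=0}^d\alpha_i^2=q(m)-2n\bar m+n^2,
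\]
where $q(m):=m_1^2+\cdots+m_d^2+\bar m^2$. In view of~\eqref{eq:first}, it suffices to bound
\[
S(\xi):=\sum_{m\in\Z^d}\e\Big(\frac{\sqrt2}{2}\,q(m)+\xi\cdot m\Big)\prod_{i=1}^dg_i(m_i)
\]
uniformly in $\xi\in\R^d$. Since $q(m+h)-q(m)=q(h)+2\sum_im_i(h_i+\bar h)$, expanding the square yields
\[
|S(\xi)|^2\le\sum_{h\in\Z^d}\prod_{i=1}^d\Big|\sum_{k\in\Z}g_i(k+h_i)\,g_i(k)\,\e\big(\sqrt2\,(h_i+\bar h)k\big)\Big| .
\]
By~\eqref{eq:corr}, the right hand side is at most a constant times the sum in Lemma~\ref{lem:alias}.
\end{proof}

Our last auxiliary result shows that $v_{b,r}$ is concentrated near one latitude and two longitudes.

\begin{proposition}\label{prop:point}
Let $d=1$, $0\le b\le s$ and $E_b(p):=\exp\big(-(\sqrt{np}-b/\sqrt2)^2/8\big)$. Then
\begin{equation}\label{eq:point}
|v_{b,r}(z)|\le C\sqrt{n+1}\,E_b(p)\sum_\pm\big(1+L_b|\phi\pm\phi_{b,r}|_*\big)^{-2}.
\end{equation}
\end{proposition}
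\begin{proof}
For $n<500$ the estimate holds after enlarging $C$, so let $n\ge500$. Set $A(m):=w_b(m)Q_m(p)$. By~\eqref{eq:Zm} and~\eqref{eq:v},
\begin{equation}\label{eq:vA}
|v_{b,r}(z)|\le\sqrt{\frac{n+1}{2L_b}}\,\sum_\pm\big|\widehat A(\phi\pm\phi_{b,r})\big| .
\end{equation}
Both $A(m)$ and $\nabla^2A(m)$ vanish unless $m\ge0$ and $a_b-\eta_b<m<a_{b+1}+\eta_{b+1}+2$. Since $a_b=(b^2+b-1)/2$, it follows from~\eqref{eq:Lb} that these indices satisfy
\[
b^2/2-1\le m\le b^2/2+5b+7 .
\]
Hence there are at most $CL_b$ of them, and for each one
\[
m\le3n/4,\qquad L_b^2\le C(1+m),\qquad|\sqrt m-b/\sqrt2|\le C .
\]
For such $m$, Corollary~\ref{cor:binomial} gives $|\nabla^\nu Q_m(p)|\le CL_b^{-1/2-\nu}E_b(p)$, $\nu=0,1,2$. Also, \eqref{eq:eta} gives $|\nabla^\nu w_b|\le CL_b^{-\nu}$ on all of $\Z$. Applying~\eqref{eq:leibniz}, we obtain
\[
\sum_m|A(m)|\le CL_b^{1/2}E_b(p),\qquad\sum_m|\nabla^2A(m)|\le CL_b^{-3/2}E_b(p).
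\]
Lemma~\ref{lem:parts} with $W=L_b$ and~\eqref{eq:vA} now prove~\eqref{eq:point}.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:flat}}

Expanding the determinant in~\eqref{eq:U} writes $L^{d/2}U_{\beta\alpha}$ as a signed sum of $d!$ exponentials. The phase of each is an affine function of $\alpha$, because the $k_b(\alpha)$ are affine. By~\eqref{eq:Z} and~\eqref{eq:F}, $F_\beta(z)$ is therefore $\sqrt D\,L^{-d/2}$ times a combination, with unimodular coefficients, of $d!$ sums of the form~\eqref{eq:theta}. Since $D=\binom Ld\le L^d/d!$, Proposition~\ref{prop:theta} gives $|F_\beta(z)|\le C\sqrt{d!}$. The last assertion follows because $H^2$ is the orthogonal sum of the spaces ${\cal P}_n^d$. \hfill$\Box$

\subsection{Proof of Theorem~\ref{theo:local}}

The case $n=0$ is trivial. By~\eqref{eq:Jv}, $|v_{2s-b,L_b-1-r}|=|v_{b,r}|\circ\iota$. Hence it is enough to prove both estimates for the bands $b\le s$. The substitution $x=\sqrt{np}$ and~\eqref{eq:Lb} give
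\[
\int_0^1E_b(p)\dd p\le\frac2n\int_0^\infty x\exp\big(-(x-b/\sqrt2)^2/8\big)\dd x\le\frac{CL_b}{n+1}.
\]
Moreover $\int_0^1(1+L_b|\phi|_*)^{-2}\dd\phi\le2/L_b$. Integrating~\eqref{eq:point} proves the first estimate in~\eqref{eq:local}.

Since the longitudes $\pm\phi_{b,r}$ have spacing $1/(2L_b)$, we have
\[
\sum_{r=0}^{L_b-1}\sum_\pm\big(1+L_b|\phi\pm\phi_{b,r}|_*\big)^{-2}\le C,\qquad\text{and also}\qquad\sum_{b\ge0}E_b(p)\le C .
\]
Summing~\eqref{eq:point} over $r$ and $b$ proves the second estimate. \hfill$\Box$

\section{Uniformly bounded eigenfunctions on the three-sphere}\label{sec:eig}

We now use Theorem~\ref{theo:local} to pass from ${\cal P}_n^1$ to the whole eigenspace ${\cal H}_n$. Identify $x=(z_0,z_1)\in\Sp^3$ with
\[
G_x:=\begin{pmatrix}z_0&-\bar z_1\\ z_1&\bar z_0\end{pmatrix}\in SU(2).
\]
Under this identification $\sigma$ is the Haar measure. For $u,v\in{\cal P}_n^1$ we define
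\begin{equation}\label{eq:Y}
Y_{u,v}(x):=\sqrt{n+1}\int_{\Sp^3}u(G_x\zeta)\,\overline{v(\zeta)}\dd\sigma(\zeta).
\end{equation}

\begin{lemma}\label{lem:Y}
For all $u,u',v,v'\in{\cal P}_n^1$ we have $Y_{u,v}\in{\cal H}_n$ and
\begin{gather}
\langle Y_{u,v},Y_{u',v'}\rangle=\langle u,u'\rangle\,\langle v',v\rangle,\qquad\overline{Y_{u,v}}=Y_{Ju,Jv},\label{eq:schur}\\
\|Y_{u,v}\|_{L^\infty}\le\sqrt{n+1}\,\|u\|_{L^\infty}\|v\|_{L^1}.\label{eq:holder}
\end{gather}
\end{lemma}
\begin{proof}
For fixed $\zeta\in\Sp^3$, the map $x\mapsto G_x\zeta$ is real linear and preserves the norm, so it is an orthogonal transformation of $\R^4$. As $u$ is a homogeneous harmonic polynomial of degree $n$, so is $x\mapsto u(G_x\zeta)$. Hence $Y_{u,v}\in{\cal H}_n$.

The first identity in~\eqref{eq:schur} is Schur's orthogonality relation for the irreducible representation of $SU(2)$ on ${\cal P}_n^1$, which has dimension $n+1$~\cite[Sections~5.2 and~5.4]{Fo}. The second follows from the change of variables $\zeta\mapsto\iota\zeta$, since $\iota$ commutes with $G_x$. Finally, \eqref{eq:holder} is immediate from~\eqref{eq:Y}.
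\end{proof}

\begin{theorem}\label{theo:main}
There is an absolute constant $C$ such that, for every $n\ge0$, the space ${\cal H}_n$ has an orthonormal basis of real functions bounded by $C$. Hence $L^2(\Sp^3)$ has a uniformly bounded orthonormal basis of real eigenfunctions of the Laplace--Beltrami operator.
\end{theorem}
\begin{proof}
Let $v_0,\ldots,v_n$ be any orthonormal basis of ${\cal P}_n^1$ satisfying the two bounds in~\eqref{eq:local}. With the matrix~\eqref{eq:H}, set
\[
u_a:=\sum_{j=0}^nH^{(n+1)}_{aj}v_j,\qquad a=0,\ldots,n .
\]
This is again an orthonormal basis. The entries of $H^{(n+1)}$ are at most $\sqrt{2/(n+1)}$ in modulus, so the second bound in~\eqref{eq:local} gives $\|u_a\|_{L^\infty}\le C$. By Lemma~\ref{lem:Y} and the first bound in~\eqref{eq:local}, the $(n+1)^2$ functions $Y_{u_a,v_j}$ form an orthonormal basis of ${\cal H}_n$ with
\begin{equation}\label{eq:bounded}
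\|Y_{u_a,v_j}\|_{L^\infty}\le C .
\end{equation}
It remains to obtain a real basis. By~\eqref{eq:Jv}, $J$ permutes the functions $v_{b,r}$ up to sign, and the permutation is an involution.

Suppose first that $n$ is even, so that $J^2=1$. We replace each pair of distinct elements $v,\pm Jv$ by $(v+Jv)/\sqrt2$ and ${\rm i}(v-Jv)/\sqrt2$. An element with $Jv=-v$ is replaced by ${\rm i}v$. The new orthonormal basis $\{v_j\}$ is fixed by $J$ and satisfies~\eqref{eq:local} with $C$ replaced by $\sqrt2\,C$. Since $H^{(n+1)}$ is real, the $u_a$ are fixed by $J$ too. Then every $Y_{u_a,v_j}$ is real by~\eqref{eq:schur}.

Suppose now that $n$ is odd, and take $\{v_j\}=\{v_{b,r}\}$. As $L_s$ is even, the involution has no fixed point. Let ${\cal R}$ contain one element from each pair. By~\eqref{eq:schur}, the functions $Y_{u_a,v}$, for $0\le a\le n$ and $v\in{\cal R}$, together with their conjugates $Y_{Ju_a,Jv}$, form an orthonormal basis of ${\cal H}_n$. Hence so do $\sqrt2\,{\rm Re}\,Y_{u_a,v}$ and $\sqrt2\,{\rm Im}\,Y_{u_a,v}$, and these are bounded by~\eqref{eq:bounded}.

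The spaces ${\cal H}_n$ are the eigenspaces of the Laplace--Beltrami operator, which gives the last assertion.
\end{proof}

\begin{corollary}
The group $SO(3)$, with its bi-invariant metric, has a uniformly bounded orthonormal eigenbasis. In every dimension at least three there is a compact non-flat manifold with such a basis.
\end{corollary}
\begin{proof}
The harmonics of even degree descend to an eigenbasis on $SO(3)=\Sp^3/\{\pm1\}$. On the product of $\Sp^3$ with a flat torus, multiply the basis of Theorem~\ref{theo:main} by the trigonometric basis.
\end{proof}

\begin{remark}
Theorem~\ref{theo:main} concerns the existence of one bounded eigenbasis. It says nothing about the stronger property, also studied in~\cite{TZ}, that all normalized eigenfunctions are uniformly bounded. That property fails on $\Sp^3$. Our proof uses the group structure of $\Sp^3$, and we do not settle the existence of a bounded eigenbasis on $\Sp^2$ or on $\Sp^k$ with $k\ge4$.
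\end{remark}

\appendix
\section{Proofs of results in Section~\ref{sec:profiles}}\label{sec:app}

\begin{proof} (Lemma~\ref{lem:poisson}.)
Let $m\ge0$, $g:=g_\lambda$ and $u:=\sqrt m-\sqrt\lambda$. For $m\ge1$ and $\lambda>0$ we have $m!\ge\sqrt{2\pi m}\,m^m\exp(-m)$ and $\log(\lambda/m)\le2(\sqrt{\lambda/m}-1)$. Hence
\begin{equation}\label{eq:stirling}
g(m)^2\le(2\pi m)^{-1/2}\exp\big(m-\lambda+m\log(\lambda/m)\big)\le(1+m)^{-1/2}\exp(-u^2).
\end{equation}
The outer inequality also holds when $m=0$ or $\lambda=0$.

Suppose $\lambda\ge1$. From $g(m-1)=\sqrt{m/\lambda}\,g(m)$ and $g(m-2)=\lambda^{-1}\sqrt{m(m-1)}\,g(m)$ we obtain
\[
\nabla g(m)=-\frac u{\sqrt\lambda}\,g(m),\qquad
\nabla^2g(m)=\frac{u^2-m+\sqrt{m(m-1)}}{\lambda}\,g(m).
\]
Now $0\le m-\sqrt{m(m-1)}\le1$ and $\sqrt{1+m}\le(2+|u|)\sqrt\lambda$. Thus
\[
|\nabla^\nu g(m)|\le C(1+|u|)^4(1+m)^{-\nu/2}g(m),
\]
and~\eqref{eq:g1} follows from~\eqref{eq:stirling}.

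If $\lambda<1$, then $g(m)\le(m!)^{-1/2}$, so $g$ and its differences decay faster than any exponential, uniformly in $\lambda$. Since $u^2\le m+1$, \eqref{eq:g1} holds in this case too.

Finally, $W\le(2+|u|)\sqrt{1+m}$ and $|m-\lambda|\le(2|u|+u^2)W$. The function $(2+|u|)^{5/2}\exp(-u^2/8+|u|/4)$ is bounded, so~\eqref{eq:g1} implies~\eqref{eq:g2} for $m\ge0$. For $m<0$ the left hand side of~\eqref{eq:g2} is zero.
\end{proof}

\begin{proof} (Corollary~\ref{cor:binomial}.)
By~\eqref{eq:factor}, $Q_m(p)=A(m)g_{np}(m)$ for all $m\in\Z$, where $A(m):=c_ng_{n(1-p)}(n-m)$. For every integer $m'\le3n/4$, \eqref{eq:g1} gives
\[
|\nabla^\nu A(m')|=c_n\big|(\nabla^\nu g_{n(1-p)})(n-m'+\nu)\big|\le C(1+n)^{-\nu/2}.
\]
Since $m\le n$, the result follows from the product rule, with $B=g_{np}$, and~\eqref{eq:g1}.
\end{proof}

\begin{proof} (Lemma~\ref{lem:parts}.)
We have $\widehat{\nabla^2A}(t)=(1-\e(t))^2\widehat A(t)$ and $|1-\e(t)|\ge4|t|_*$. Hence $|\widehat A(t)|\le K\min\{1,(W|t|_*)^{-2}\}$, which implies the claim.
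\end{proof}

\begin{proof} (Corollary~\ref{cor:fourier}.)
By~\eqref{eq:g2}, Lemma~\ref{lem:parts} applies to $g_\lambda$ with $K=CW^{1/2}$. Integrating the resulting bound gives~\eqref{eq:L1hat}.

Next, let $A(m):=g_\lambda(m+h)g_\lambda(m)$. Since $W\ge1$, shifting $m$ by at most two changes the right hand side of~\eqref{eq:g2} by a bounded factor. Also,
\[
|m+h-\lambda|+|m-\lambda|\ge\tfrac12\big(|h|+|m-\lambda|\big).
\]
Therefore~\eqref{eq:leibniz} and~\eqref{eq:g2} yield
\[
|\nabla^\nu A(m)|\le CW^{-1-\nu}\exp\Big(-\frac{|h|+|m-\lambda|}{16W}\Big),\qquad\nu=0,2 .
\]
Summing over $m$, we see that Lemma~\ref{lem:parts} applies with $K=C\exp(-|h|/(16W))$. This is~\eqref{eq:corr}.
\end{proof}

\end{document}
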